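\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\ind}{\operatorname{index}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
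\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of the multiplicity one theorem]{A short proof of the multiplicity one theorem for the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Zhou's theorem: for a bumpy metric on a closed manifold of dimension between 3 and 7, the $k$-th width is the area of a two-sided minimal hypersurface of multiplicity one and index at most $k$.

The proof uses neither prescribed mean curvature nor the Allen--Cahn equation. We compare the widths of two nearby metrics through an explicit map which flattens a small open set onto the hypersurface, so that extra sheets cancel modulo 2.
\end{abstract}

\maketitle

\setcounter{section}{-1}

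\section{Introduction}

Let $(M^{n+1},g)$ be a closed connected Riemannian manifold, $3\leq n+1\leq 7$. By Almgren \cite{Almgren62}, the mod 2 boundaries in $M$ form a space with the weak homotopy type of $\R\mathbb{P}^\infty$. Min-max for the area over families that detect its cohomology gives the {\em volume spectrum} $\{\om_k(M,g)\}_{k\in\N}$ of Gromov \cite{Gromov88}, Guth \cite{Guth09} and Marques--Neves \cite{MN17}. The theory of Almgren \cite{Almgren65}, Pitts \cite{Pitts81} and Schoen--Simon \cite{SS81}, together with the index estimates of Marques--Neves \cite{MN16}, provides disjoint, connected, closed, embedded minimal hypersurfaces $\Si_1,\dots,\Si_l$ and positive integers $m_1,\dots,m_l$ with
\begin{equation}\label{E:realization}
\om_k(M,g)=\sum_{i=1}^l m_i\Area_g(\Si_i),\qquad \sum_{i=1}^l\ind(\Si_i)\leq k.
\end{equation}

Marques and Neves conjectured that for generic metrics one can take all $m_i=1$ and all $\Si_i$ two-sided \cite{MN16,MN21}. Zhou \cite{Zhou20} proved this for every {\em bumpy} metric, that is, whenever no closed immersed minimal hypersurface has a nontrivial Jacobi field. Such metrics are generic by White \cite{White91,White17}. The purpose of this paper is to give a short proof of Zhou's theorem \cite[Theorems A and 5.2]{Zhou20}.

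\begin{theoremA}
Let $g$ be a bumpy metric on a closed connected manifold $M^{n+1}$, $3\leq n+1\leq 7$, and let $k\in\N$. Then there are disjoint, smooth, connected, closed, embedded, two-sided minimal hypersurfaces $\Si_1,\dots,\Si_l$ such that
\[ \om_k(M,g)=\sum_{i=1}^l\Area_g(\Si_i)\quad\text{and}\quad\sum_{i=1}^l\ind(\Si_i)\leq k. \]
Moreover, their union is a boundary modulo 2.
\end{theoremA}

\begin{remark}
We know of two earlier routes to Theorem A. Zhou approximates the area by a prescribed mean curvature functional. This requires the regularity theory of Zhou--Zhu \cite{ZZ20}, a relative multi-parameter min-max theory for that functional with its own compactness theorem and index bound, and a deformation and lifting of sweepouts. The same approximation underlies the refinements in \cite{ChuLi} and the extensions in \cite{SWZ,TWang,JiaoZou}. The second route is through the Allen--Cahn equation. It was carried out by Chodosh--Mantoulidis \cite{CM20} for $n+1=3$, and in a recent preprint of Liu--Luo--Wang--Wei--Wei--Wu \cite{LLWWWW} for $n+1\leq7$. It rests on sheeting and curvature estimates for stable phase transitions, and reaches $\om_k$ through Dey's comparison theorem \cite{Dey22}. It also gives information on arbitrary solutions of bounded energy and index, which our method does not address.
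\end{remark}

\begin{remark}
We quote four results: the formula \eqref{E:realization}, the approximation of sweepouts by mass-continuous ones, Sharp's compactness theorem, and the implicit function theorem. They are stated in Section \ref{S:prelim}. All of them predate \cite{Zhou20} and are used there as well. We prove no new min-max, regularity or index theorem.
\end{remark}

Theorem A is deduced from the following criterion, which involves neither bumpiness nor the Morse index.

\begin{theoremB}
Let $(M^{n+1},g)$ be closed and connected, $n\geq2$. Let $\Si$ be a smooth, closed, embedded minimal hypersurface with components $\Si_1,\dots,\Si_l$, and let $k,m_1,\dots,m_l$ be positive integers. Suppose that
\begin{equation}\label{E:persistence}
\om_k(M,g')=\sum_{i=1}^l m_i\Area_{g'}(\Si_i)
\end{equation}
for every metric $g'$ which is sufficiently $C^\infty$-close to $g$ and for which $\Si$ is minimal. Then all $m_i=1$ and $\Si$ is a boundary modulo 2. In particular, $\Si$ is two-sided.
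\end{theoremB}

\subsection{Sketch of the proof}
Near a bumpy metric, $\om_k$ takes its values among finitely many continuous functions of the metric, each a weighted area of nondegenerate minimal hypersurfaces. It therefore agrees with one of them on an open set of metrics. This reduces Theorem A to Theorem B.

For Theorem B, let $t$ be the signed distance to $\Si$, and enlarge $g$ to $g+\de h$, where $h=t^2g+dt^2$ near $\Si$. By \eqref{E:persistence} the width does not change, although every hyperplane that is not tangent to $\Si$ gains area. We spend this gain on a map $F:(M,g+\de h)\to(M,g)$ which is homotopic to the identity, does not increase area, and flattens a small open set onto $\Si$. Near $\Si$, the map multiplies $t$ by $1-\chi(x)$, where $\chi$ is a cutoff function on $\Si$. The main cost is $t^2|\nabla\chi|^2$. Points have zero capacity when $n\geq2$, so this cost is small on average, and a tangential displacement of order $t^2$ makes it small pointwise.

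Now push a nearly optimal sweepout forward by $F$. In the flattened region the sheets of each cycle cancel in pairs, and at most one remains. So if we enlarge $g$ slightly in that region, the width grows at most as fast as the area of one copy of $\Si_i$. By \eqref{E:persistence} it grows as fast as the area of $m_i$ copies, whence $m_i=1$. If $\Si_i$ is one-sided, essentially no sheet remains, which is a contradiction.

Several ingredients have antecedents. Collapsing a mod 2 sweepout so that its sheets cancel is Guth's bend-and-cancel argument \cite{Guth09}. The use of a logarithmic cutoff to rule out multiplicity is the idea of the catenoid estimate of Ketover--Marques--Neves \cite{KMN20}. An area-decreasing retraction onto a strictly stable hypersurface appears in \cite{MN16}. Extracting information from the dependence of $\om_k$ on the metric comes from Irie--Marques--Neves \cite{IMN18} and Marques--Neves--Song \cite{MNS19}. The new points are the map $F$, which exists near any minimal hypersurface, stable or not, and its use in Theorem B.

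\subsection{Outline of the paper}
Section \ref{S:prelim} collects the quoted results. Section \ref{S:collapse} constructs the map $F$. Theorem B is proved in Section \ref{S:criterion} and Theorem A in Section \ref{S:bumpy}. Appendix \ref{A:compactness} contains the proof of a standard compactness lemma.

\section{Widths and minimal hypersurfaces under a change of metric}
\label{S:prelim}

\subsection*{Notations}
Metrics are smooth, and the space of metrics carries the $C^\infty$ topology. Hypersurfaces are smooth, closed and embedded. We do not assume that $M$ is orientable.

We write $\Z_n(M,\mZ_2)$ for the space of mod 2 flat chains $T=\partial\Om$, where $\Om\subset M$ has finite perimeter, with the flat topology. The measure $\|T\|=|D\mathbf 1_\Om|$ is the restriction of $\mH^n$ to the reduced boundary $\partial^*\Om$, and $\M_g(T)=\|T\|(M)$ is the mass. In particular,
\begin{equation}\label{E:density}
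\|T\|(E)\leq\mH^n(E)\quad\text{for every Borel set }E\subset M.
\end{equation}

For a hyperplane $P\subset T_xM$ and a symmetric 2-tensor $b$, we let $\tr_Pb$ be the trace of $b|_P$. For a smooth map $F:M\to M$, we let $J_PF$ be the Jacobian of $dF|_P$. These quantities and all measures refer to $g$ unless another metric is indicated. In an integral against $\|T\|$, the letter $P$ stands for the approximate tangent plane of $T$.

The push-forward $F_\#$ of mod 2 chains commutes with $\partial$ and is Lipschitz for the mass and flat norms \cite[4.2.26]{Federer}. Up to a null set, $F_\#T$ is carried by the points with an odd number of preimages in $\partial^*\Om$. The area formula gives
\begin{equation}\label{E:area formula}
\|F_\#T\|(E)\leq\int_{F^{-1}(E)}J_PF\,d\|T\|.
\end{equation}

\subsection{The volume spectrum}
Let $\bar\lambda$ generate $H^1(\Z_n(M,\mZ_2),\mZ_2)$. A continuous map $\Phi:X\to\Z_n(M,\mZ_2)$ from a finite cubical complex is a {\em $k$-sweepout} if $\Phi^*(\bar\lambda^k)\neq0$. The {\em $k$-width} is
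\[ \om_k(M,g)=\inf_\Phi\,\sup_{x\in X}\M_g(\Phi(x)), \]
where $\Phi$ ranges over the $k$-sweepouts with no concentration of mass, meaning that $\sup_{x,p}\|\Phi(x)\|(B_r(p))\to0$ as $r\to0$.

\begin{theorem}[{\cite[Lemma 3.8 and Corollary 3.12]{MN17}}]\label{T:mass continuous}
A map $X\to\Z_n(M,\mZ_2)$ that is continuous in the mass norm has no concentration of mass. The infimum defining $\om_k(M,g)$ is unchanged if it is taken over the $k$-sweepouts that are continuous in the mass norm.
\end{theorem}

\begin{theorem}[{\cite{MN16}; see \cite[Lemma 2.1 and Proposition 2.2]{IMN18}}]\label{T:realization}
Let $3\leq n+1\leq7$. The function $g\mapsto\om_k(M,g)$ is continuous. For every metric $g$ there are disjoint connected minimal hypersurfaces $\Si_i$ and positive integers $m_i$ satisfying \eqref{E:realization}.
\end{theorem}

The next lemma is the only place where we handle sweepouts.

\begin{lemma}\label{L:comparison}
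Let $F:M\to M$ be smooth and smoothly homotopic to the identity. Let $g_1,g_2$ be metrics and $\beta\in\R$. If $\M_{g_2}(F_\#T)\leq\M_{g_1}(T)+\beta$ for all $T\in\Z_n(M,\mZ_2)$, then $\om_k(M,g_2)\leq\om_k(M,g_1)+\beta$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a mass-continuous $k$-sweepout. Then $F_\#\Phi$ is mass-continuous. If $F_s$ is a smooth homotopy from the identity to $F$, the homotopy formula bounds the flat distance between $(F_s)_\#T$ and $(F_{s'})_\#T$ by $C|s-s'|\M_{g_1}(T)$. Hence $(F_s)_\#\Phi$ is a homotopy in the flat topology, and $F_\#\Phi$ is a $k$-sweepout. By Theorem \ref{T:mass continuous},
\[ \om_k(M,g_2)\leq\sup_x\M_{g_2}(F_\#\Phi(x))\leq\sup_x\M_{g_1}(\Phi(x))+\beta, \]
and the infimum of the right side over $\Phi$ is $\om_k(M,g_1)+\beta$.
\end{proof}

\subsection{Continuation and compactness}
The first statement is the implicit function theorem for the minimal surface equation.

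\begin{theorem}[{\cite[Theorem 2.1]{White91}}]\label{T:IFT}
Let $\Ga$ be a $g$-minimal hypersurface with no nontrivial Jacobi field. There is a $C^{2,\alpha}$-neighborhood of $\Ga$ which, for every $g'$ near $g$, contains exactly one $g'$-minimal hypersurface $\Ga(g')$. It is a normal graph over $\Ga$ and depends continuously on $g'$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 2.3 and A.6]{Sharp17}}]\label{T:Sharp}
Let $3\leq n+1\leq7$ and $g_j\to g$. Let $\Ga_j$ be connected $g_j$-minimal hypersurfaces with uniformly bounded area and index. Then a subsequence converges in Hausdorff distance to a connected $g$-minimal hypersurface $\Ga$. Away from a finite set $\mathcal Y\subset\Ga$ the convergence is smooth and graphical, with some number $m\geq 1$ of sheets. If $m=1$, it is smooth everywhere.
\end{theorem}

The following consequence is well known. We prove it in Appendix \ref{A:compactness}.

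\begin{lemma}\label{L:one sheet}
If $g$ is bumpy in Theorem \ref{T:Sharp}, then $m=1$, and $\Ga_j=\Ga(g_j)$ for large $j$ along the subsequence. In particular, a bumpy metric has only finitely many connected minimal hypersurfaces with given bounds on area and index.
\end{lemma}

\section{Collapsing an open set onto a minimal hypersurface}
\label{S:collapse}

In this section and the next, $n\geq2$ and $\Si$ is a minimal hypersurface of $(M,g)$ with components $\Si_1,\dots,\Si_l$. Let $N_s$ be the open $s$-neighborhood of $\Si$, and fix $R>0$ so small that $N_{2R}$ is a tubular neighborhood. A local choice of unit normal gives Fermi coordinates $(x,t)$, in which
\[ g=\ga_t+dt^2 \]
for metrics $\ga_t$ on $\Si$. Both $t^2$ and $dt^2$ are independent of this choice, so they are defined on all of $N_{2R}$. Using a cutoff function, fix a smooth symmetric 2-tensor $h$ on $M$ such that
\begin{equation}\label{E:h}
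h=t^2g+dt^2\ \text{ on }N_R,\qquad h\text{ is positive definite on }M\setminus\Si.
\end{equation}
In each $\Si_i$ fix a small open geodesic ball $B_i$ and a unit normal along it.

\subsection{A capacity lemma}
We need a pointwise form of the fact that points have zero capacity. The proof is the classical vector field proof of Hardy's inequality.

\begin{lemma}\label{L:capacity}
Let $B=B_i$ and $\La>0$. There are a smooth function $\chi:B\to[0,1]$ and a smooth vector field $Z$ on $B$, both compactly supported, such that $\chi=1$ on a nonempty open set and, in the metric $\ga_0$,
\begin{equation}\label{E:capacity}
\Div Z+\La\big(|Z|^2+|\nabla\chi|^2+\chi\big)\leq\frac1\La.
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be the distance to the center $p$ of $B$. Choose a smooth function $\rho$ on $B\setminus\{p\}$ which vanishes near $\partial B$ and equals $\log\log(1/r)$ near $p$. Both $\rho$ and $|\nabla\rho|$ tend to infinity at $p$. Since $r\Delta r=n-1+O(r^2)$, near $p$ we have
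\[ \Delta\rho+|\nabla\rho|^2=\frac{\Delta\log(1/r)}{\log(1/r)}=\frac{2-n+O(r^2)}{r^2\log(1/r)}. \]
As $n\geq2$, there is $C_1\geq1$ with $\Delta\rho+|\nabla\rho|^2\leq C_1$ on $B\setminus\{p\}$.

Put $a=1/(2C_1\La)$, and choose $L>0$ so that $|\nabla\rho|^2\geq4\La/a$ wherever $\rho\geq L$. Take a smooth $\chi_0:\R\to[0,1]$, compactly supported in $(L,\infty)$ and equal to $1$ on some open interval, with $|\chi_0'|^2\leq a/(4\La)$. Take a smooth nonincreasing $\psi:\R\to[0,1]$ which equals $1$ on the support of $\chi_0$ and vanishes for large arguments. Set
\[ \chi=\chi_0(\rho),\qquad Z=a\,\psi(\rho)\nabla\rho. \]
Both vanish near $p$ and near $\partial B$. Since $\psi'\leq0$ and $\La a\leq\frac12$,
\[ \Div Z+\La|Z|^2\leq a\psi\big(C_1-|\nabla\rho|^2\big)+\frac a2\psi|\nabla\rho|^2\leq\frac1\La-\frac a2\psi|\nabla\rho|^2. \]
On the support of $\chi$ we have $\psi=1$, and each of $\La|\nabla\chi|^2$ and $\La\chi$ is at most $\frac a4|\nabla\rho|^2$. This proves \eqref{E:capacity}.
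\end{proof}

\subsection{The collapsing map}

\begin{proposition}\label{P:collapse}
For every $\ep\in(0,1)$ there are a smooth map $F:M\to M$, smoothly homotopic to the identity, and an open set $U\subset M$ meeting every $B_i$, such that
\begin{enumerate}[label=(\roman*)]
\item $F$ is the identity on $\Si$, and $F(U)\subset\Si$;
\item $\tr_P(F^*g-g)\leq\ep\tr_Ph$ for every hyperplane $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map will be the identity outside a compact subset of the disjoint cylinders $B_i\times(-R,R)$. So it suffices to work in one cylinder $B\times(-R,R)$.

\vspace{0.5em}
\noindent{\bf Part 1}: {\em Definition of $F$.}
Write $\dot\ga_t=\partial_t\ga_t$. Minimality of $\Si$ means $\tr_{\ga_0}\dot\ga_0=0$. Hence there is $C_0=C_0(M,g,\Si)$ with
\begin{equation}\label{E:minimality}
|\tr_{\ga_t}\dot\ga_{t'}|\leq C_0|t|\quad\text{for }|t'|\leq|t|\leq R.
\end{equation}
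Take $\chi$ and $Z$ from Lemma \ref{L:capacity} with $\La=C_0+8/\ep$, and let $\Psi_s$ be the flow of $Z$.

Let $0<\ka<\min\{1,R\}$; it will be fixed at the end. Choose a smooth $\eta:\R\to[0,1]$ with
\[ \eta=1\text{ near }0,\qquad\eta(t)=0\text{ for }|t|\geq\ka,\qquad|t\eta'(t)|\leq\ka. \]
For example, take $\eta(t)=\eta_0(\ka\log(\ka/|t|))$, where $\eta_0$ rises from $0$ to $1$ on $[0,2]$ with slope at most $1$. Define
\begin{equation}\label{E:F}
F(x,t)=(\Psi_s(x),\tau),\qquad s=\eta(t)t^2,\qquad\tau=\big(1-\eta(t)\chi(x)\big)t.
\end{equation}
Replacing $\eta$ by $\mu\eta$, $0\leq\mu\leq1$, gives a homotopy to the identity. Let $U$ be the interior of $\{\chi=1\}\times\{\eta=1\}$. Then $U$ meets $B$ and $\tau=0$ on $U$, so (i) holds.

\vspace{0.5em}
\noindent{\bf Part 2}: {\em The trace of $F^*g-g$.}
Let $P$ be a hyperplane at $(x,t)$. We may assume $|t|\leq\ka$, since otherwise the left side of (ii) is zero. Let $e_j=v_j+a_j\partial_t$, $1\leq j\leq n$, be an orthonormal basis of $P$, with $v_j\in T_x\Si$, and put $\si=(\sum_ja_j^2)^{1/2}$. Then
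\[ \tr_Ph=nt^2+\si^2\geq t^2+\si^2. \]
Constants in $O(\cdot)$ may depend on $M,g,\Si,\chi,Z$, but not on $\ka$ or $\eta$. We write $\E$ for any term of the form $O(\ka(t^2+\si^2))$. The norms $|Z|$ and $|\nabla\chi|$ refer to $\ga_0$; using $\ga_t$ instead changes them by $O(|t|)$.

Let $\hat\ga=\Psi_s^*\ga_\tau$, with $s$ and $\tau$ frozen at their values at $(x,t)$, and let $s'=ds/dt$. Since $Z$ is invariant under its own flow,
\[ F^*g(e_j,e_j)=\hat\ga(v_j+a_js'Z,\,v_j+a_js'Z)+d\tau(e_j)^2. \]
Subtracting $g(e_j,e_j)=\ga_t(v_j,v_j)+a_j^2$ and summing, we get $\tr_P(F^*g-g)=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\sum_j(\hat\ga-\ga_t)(v_j,v_j),\\
I_2&=2s'\hat\ga\Big(\sum_ja_jv_j,Z\Big)+(s')^2\si^2\hat\ga(Z,Z),\\
I_3&=\sum_jd\tau(e_j)^2-\si^2.
\end{align*}

To estimate $I_1$, note that $0\leq s\leq t^2$ and $|\tau|\leq|t|$, so Taylor's formula gives
\[ \hat\ga-\ga_t=(\ga_\tau-\ga_t)+s\,\mathcal L_Z\ga_0+O(|t|^3)=O(|t|). \]
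The $T_x\Si$-component of a unit normal of $P$ has length $\si$. Completing $\{e_j\}$ to an orthonormal basis with this normal, we find $I_1=\tr_{\ga_t}(\hat\ga-\ga_t)+O(|t|\si^2)$. Since $|\tau-t|=\eta\chi|t|$, integrating \eqref{E:minimality} gives $\tr_{\ga_t}(\ga_\tau-\ga_t)\leq C_0\eta\chi t^2$. Also $\tr_{\ga_t}\mathcal L_Z\ga_0=2\Div Z+O(|t|)$. Therefore
\[ I_1\leq\eta t^2\big(2\Div Z+C_0\chi\big)+\E. \]

For $I_2$, we have $|s'|\leq2\eta|t|+\ka|t|$ and $|\sum_ja_jv_j|_{\ga_t}\leq|\sum_ja_je_j|=\si$. Therefore
\[ I_2\leq4\eta|t|\si|Z|+\E. \]

For $I_3$, we have $d\tau=(1-\eta\chi-t\eta'\chi)\,dt-\eta t\,d\chi$, and the coefficient of $dt$ has absolute value at most $1+\ka$. So $d\tau|_P$ has norm at most $(1+\ka)\si+\eta|t||\nabla\chi|+O(t^2)$. Therefore
\[ I_3\leq2\eta|t|\si|\nabla\chi|+\eta t^2|\nabla\chi|^2+\E. \]

\vspace{0.5em}
\noindent{\bf Part 3}: {\em Choice of $\ka$.}
Add the three estimates, and apply $\si y\leq\frac\ep4\si^2+\frac1\ep y^2$ to the two mixed terms. Since $\eta^2\leq\eta$,
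\[ \tr_P(F^*g-g)\leq\eta t^2\Big[2\Div Z+\frac{16}\ep|Z|^2+\Big(1+\frac4\ep\Big)|\nabla\chi|^2+C_0\chi\Big]+\frac\ep2\si^2+\E. \]
By \eqref{E:capacity} and the choice of $\La$, the bracket is at most $2/\La\leq\ep/2$. Hence
\[ \tr_P(F^*g-g)\leq\Big(\frac\ep2+O(\ka)\Big)(t^2+\si^2), \]
and (ii) holds once $\ka$ is small.
\end{proof}

\begin{corollary}\label{C:mass}
For every sufficiently small $\de>0$ there are $F$ and $U$ as in Proposition \ref{P:collapse} with the following property. For each compact $K\subset M$ with $K\cap\Si\subset U$, there is $c>0$ such that
\begin{equation}\label{E:mass}
\M_g(F_\#T)+c\,\|F_\#T\|(K\setminus\Si)\leq\M_{g+\de h}(T)\quad\text{for all }T\in\Z_n(M,\mZ_2).
\end{equation}
\end{corollary}

\begin{proof}
Let $\de<1$ be so small that $y=\de\tr_Ph\leq1$ for all $P$, and apply Proposition \ref{P:collapse} with $\ep=\de/6$. Each eigenvalue $\mu\geq0$ of $F^*g|_P$ satisfies $\mu\leq e^{\mu-1}$, so
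\[ J_PF\leq\exp\big(\tfrac12\tr_P(F^*g-g)\big)\leq e^{y/12}\leq1+\frac y6. \]
Since $h\geq0$, the ratio of the area elements of $g+\de h$ and $g$ on $P$ is at least $\sqrt{1+y}\geq1+y/3$. By \eqref{E:area formula},
\begin{equation}\label{E:gain}
\M_g(F_\#T)+\frac\de6\int\tr_Ph\,d\|T\|\leq\M_{g+\de h}(T).
\end{equation}

The set $A=F^{-1}(K)\setminus U$ is compact. It is disjoint from $\Si$, because $F$ fixes $\Si$ pointwise and $K\cap\Si\subset U$. So by \eqref{E:h}, $\tr_Ph$ has a positive lower bound over $A$. Moreover $A\supset F^{-1}(K\setminus\Si)$, because $F(U)\subset\Si$. Using \eqref{E:area formula} again,
\[ \|F_\#T\|(K\setminus\Si)\leq2\|T\|(A)\leq C\int\tr_Ph\,d\|T\| \]
with $C$ independent of $T$. Together with \eqref{E:gain} this gives \eqref{E:mass}.
\end{proof}

\section{Hypersurfaces that keep realizing the width have multiplicity one}
\label{S:criterion}

By \eqref{E:density}, a cycle covers $\Si$ at most once. To obtain two-sidedness we also need to know which components it can cover. Let $\mathcal B$ be the finite collection of those unions of components of $\Si$ which are boundaries modulo 2, including the empty set. Given closed geodesic balls $D_i\subset B_i$, put
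\begin{equation}\label{E:K}
D=\bigcup_iD_i,\qquad K=\big(D\times[-R,R]\big)\cup\big(M\setminus N_{R/2}\big).
\end{equation}
Then $K$ is compact and $K\cap\Si=D$.

\begin{lemma}\label{L:trace}
There is $C_2>0$ such that for every $S\in\Z_n(M,\mZ_2)$ there is $\Ga\in\mathcal B$ with
\[ \|S\|(D\setminus\Ga)\leq C_2\,\|S\|(K\setminus\Si). \]
\end{lemma}

\begin{proof}
We use standard facts on $BV$ functions \cite[Chapter 3]{AFP}; constants do not depend on $S$. Write $S=\partial\Om$ and $u=\mathbf 1_\Om$. For each of the finitely many components $W$ of $M\setminus\Si$, the set $W'=W\setminus\overline{N}_{R/2}$ is a connected smooth domain. The relative isoperimetric inequality gives $c_W\in\{0,1\}$ with
\begin{equation}\label{E:Poincare}
\int_{W'}|u-c_W|\leq C\|S\|(W')\leq C\|S\|(K\setminus\Si).
\end{equation}
Let $\Ga\in\mathcal B$ be the mod 2 boundary of the union of those $W$ with $c_W=1$.

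Suppose $\Si_i\not\subset\Ga$. Then the constants $c_W$ on the two sides of $D_i$ have a common value $c_i$. If $u^\pm$ denote the traces of $u$ on $D_i$ from the two sides, then
\[ \|S\|(D_i)=\int_{D_i}|u^+-u^-|\leq\int_{D_i}|u^+-c_i|+\int_{D_i}|u^--c_i|. \]
For almost every $(x,t)$ with $t>0$, the difference $|u^+(x)-u(x,t)|$ is at most the variation of $u$ along $\{x\}\times(0,R)$. Integrating over $x\in D_i$ and averaging over $t\in(R/2,R)$ gives
\[ \int_{D_i}|u^+-c_i|\leq C\|S\|\big(D_i\times(0,R)\big)+C\int_{D_i\times(R/2,R)}|u-c_i|. \]
By \eqref{E:Poincare}, the right side is at most $C\|S\|(K\setminus\Si)$. The same holds for $u^-$, and we sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We apply \eqref{E:persistence} to two metrics and compare their widths.

\vspace{0.5em}
\noindent{\bf Step 1}: {\em A metric with the same width as $g$.}
Near $\Si$,
\[ g+\de h=(1+\de t^2)\ga_t+(1+\de+\de t^2)\,dt^2. \]
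This metric induces $\ga_0$ on $\Si$, and it multiplies the second fundamental form of $\Si$ by the constant $(1+\de)^{-1/2}$. So $\Si$ remains minimal and each $\Si_i$ keeps its area. Fix $\de>0$ so small that both \eqref{E:persistence} and Corollary \ref{C:mass} apply. Then
\begin{equation}\label{E:first metric}
\om_k(M,g+\de h)=\om_k(M,g).
\end{equation}
Let $F$ and $U$ be given by the corollary. Choose closed geodesic balls $D_i\subset B_i\cap U$ of positive radius, define $K$ by \eqref{E:K}, and let $c$ and $C_2$ be the constants in \eqref{E:mass} and Lemma \ref{L:trace}.

\vspace{0.5em}
\noindent{\bf Step 2}: {\em A metric that detects the multiplicities.}
Choose a smooth $f:M\to[0,1]$ supported in $D\times[-R,R]$, with $\partial_tf=0$ along $\Si$ and $\int_{\Si_i}f>0$ for every $i$. For $\theta>0$ put $g_\theta=(1+\theta f)^{2/n}g$, so that
\[ \M_{g_\theta}(S)=\M_g(S)+\theta\int f\,d\|S\|. \]
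The conformal factor has zero normal derivative along $\Si$, so $\Si$ is $g_\theta$-minimal. Fix $\theta>0$ so small that \eqref{E:persistence} applies to $g_\theta$ and $\theta(C_2+1)\leq c$. Then
\begin{equation}\label{E:second metric}
\om_k(M,g_\theta)=\om_k(M,g)+\theta\sum_im_i\int_{\Si_i}f.
\end{equation}

\vspace{0.5em}
\noindent{\bf Step 3}: {\em Comparison.}
Let $\Ga_0\in\mathcal B$ maximize $\int_\Ga f$ over $\Ga\in\mathcal B$. Let $T\in\Z_n(M,\mZ_2)$ and $S=F_\#T$, and take $\Ga$ from Lemma \ref{L:trace}. The support of $f$ lies in $\Ga\cup(D\setminus\Ga)\cup(K\setminus\Si)$. Using \eqref{E:density} on $\Ga$, we obtain
\[ \int f\,d\|S\|\leq\int_{\Ga_0}f+(C_2+1)\|S\|(K\setminus\Si). \]
By the choice of $\theta$ and \eqref{E:mass},
\[ \M_{g_\theta}(S)\leq\M_g(S)+c\,\|S\|(K\setminus\Si)+\theta\int_{\Ga_0}f\leq\M_{g+\de h}(T)+\theta\int_{\Ga_0}f. \]
Lemma \ref{L:comparison} now gives
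\[ \om_k(M,g_\theta)\leq\om_k(M,g+\de h)+\theta\int_{\Ga_0}f. \]
In view of \eqref{E:first metric} and \eqref{E:second metric}, this says
\[ \sum_im_i\int_{\Si_i}f\leq\int_{\Ga_0}f. \]
Here $\Ga_0\subset\Si$, every $m_i\geq1$, and every $\int_{\Si_i}f$ is positive. Hence all $m_i=1$ and $\Si=\Ga_0$ is a boundary modulo 2. The region it bounds lies on exactly one side of $\Si$ at each point, so $\Si$ is two-sided.
\end{proof}

\begin{remark}
The assumption $n\geq2$ entered Theorem B only through Lemma \ref{L:capacity}. Some hypothesis such as \eqref{E:persistence} is needed, since Wang--Zhou \cite{WZ22} have constructed non-bumpy metrics with a width that is realized only with multiplicity two.
\end{remark}

\section{Application to bumpy metrics}
\label{S:bumpy}

\begin{proof}[Proof of Theorem A]
Let $\V$ be the set of formal sums $V=\sum_im_i\Si_i$ of disjoint connected $g$-minimal hypersurfaces, with positive integer coefficients, that satisfy \eqref{E:realization}. It is nonempty by Theorem \ref{T:realization} and finite by Lemma \ref{L:one sheet}. By Theorem \ref{T:IFT} there is an open neighborhood $\U$ of $g$ such that, for each $V\in\V$ and $g'\in\U$, the hypersurfaces $\Si_i(g')$ are defined and disjoint. The functions
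\[ A_V(g')=\sum_im_i\Area_{g'}(\Si_i(g')) \]
are continuous on $\U$.

\vspace{0.5em}
\noindent{\bf Step 1}: {\em After shrinking $\U$, every $g'\in\U$ satisfies $\om_k(M,g')=A_V(g')$ for some $V\in\V$.}

Suppose this fails along a sequence $g_j\to g$. Let $\sum_im_{j,i}\Si_{j,i}$ be given by Theorem \ref{T:realization} for $g_j$. The widths $\om_k(M,g_j)$ converge to $\om_k(M,g)$, and the monotonicity formula gives a uniform positive lower bound for the areas of the $\Si_{j,i}$. So, along a subsequence, the number of components and the multiplicities $m_{j,i}=m_i$ do not depend on $j$. By Lemma \ref{L:one sheet} we may also assume that each $\Si_{j,i}$ converges smoothly to a connected $g$-minimal hypersurface $\Si_i$, and that $\Si_{j,i}=\Si_i(g_j)$.

The last equality shows that the $\Si_i$ are distinct. As smooth limits of disjoint hypersurfaces they cannot cross, so they are disjoint by the strong maximum principle. Under smooth convergence the area is continuous and the index is lower semicontinuous. Hence $V=\sum_im_i\Si_i$ belongs to $\V$, and $\om_k(M,g_j)=A_V(g_j)$. This is a contradiction.

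\vspace{0.5em}
\noindent{\bf Step 2}: {\em Some $V\in\V$ has multiplicity one and is a boundary.}

By Step 1, the finitely many relatively closed sets
\[ \U_V=\{g'\in\U:\om_k(M,g')=A_V(g')\},\qquad V\in\V, \]
cover $\U$. A finite union of nowhere dense sets is nowhere dense, so for some $V=\sum_im_i\Si_i$ the set $\U_V$ has an interior point $\bar g$.

Put $\bar\Si=\bigcup_i\Si_i(\bar g)$. If $g'\in\U_V$ and $\bar\Si$ is $g'$-minimal, then $\Si_i(g')=\Si_i(\bar g)$ by the uniqueness in Theorem \ref{T:IFT}. Hence
\[ \om_k(M,g')=\sum_im_i\Area_{g'}(\Si_i(\bar g)). \]
This is the hypothesis of Theorem B for $(M,\bar g)$ and $\bar\Si$. So all $m_i=1$, and $\bar\Si$ is a two-sided mod 2 boundary. Since $\bar\Si$ is a normal graph over $\bigcup_i\Si_i$, the latter is also a two-sided mod 2 boundary. Finally, $V\in\V$ satisfies \eqref{E:realization} for the original metric $g$, which gives the asserted area and index.
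\end{proof}

\begin{remark}
The only properties of $\om_k$ that we used are Theorem \ref{T:realization} and Lemma \ref{L:comparison}. Both also hold for the min-max value of a single nontrivial homotopy class of maps from a $k$-dimensional complex into $\Z_n(M,\mZ_2)$; see \cite[Theorem 1.2]{MN16} for the analogue of \eqref{E:realization}. So Theorem A holds for these values with the same proof.
\end{remark}

\appendix

\section{Proof of Lemma \ref{L:one sheet}}
\label{A:compactness}

The argument is standard; compare \cite[Section 4]{Sharp17}. Suppose $m\geq2$. We work in a tubular neighborhood of $\Ga$, which contains $\Ga_j$ for large $j$. If $\Ga$ is one-sided, we lift everything to the double cover of this neighborhood in which $\Ga$ becomes two-sided. Since $g$ is bumpy, the lift of $\Ga$ still has no nontrivial Jacobi field.

Over compact subsets of $\Ga\setminus\mathcal Y$, the hypersurface $\Ga_j$ consists of graphs $u_j^1<\dots<u_j^m$, all solving the minimal surface equation of the same metric $g_j$. So $u_j^m-u_j^1$ is a positive solution of a homogeneous linear elliptic equation whose coefficients converge to those of the Jacobi operator of $\Ga$. Normalize it to be $1$ at a fixed point. By the Harnack inequality and Schauder estimates, a subsequence converges to a positive Jacobi field on $\Ga\setminus\mathcal Y$. Hence $\Ga\setminus\mathcal Y$ is stable \cite{FCS80}. Finite sets have zero capacity, so $\Ga$ is stable, and by nondegeneracy it is strictly stable.

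Let $\lambda_j$ and $\varphi_j>0$, with $\max\varphi_j=1$, be the first eigenvalue and eigenfunction of the stability operator of $\Ga(g_j)$. They converge to those of $\Ga$, so $\lambda_j$ and $\varphi_j$ have uniform positive lower bounds for large $j$. The normal graph of $s\varphi_j$ over $\Ga(g_j)$ has mean curvature $s\lambda_j\varphi_j+O(s^2)$, uniformly in $j$. Thus for some $s_0>0$ independent of $j$, the graphs with $|s|<s_0$ foliate a region containing a fixed neighborhood of $\Ga$, and for $s\neq0$ their mean curvature vectors point strictly toward $\Ga(g_j)$. For large $j$ this region contains $\Ga_j$. The maximum principle, applied where $|s|$ is largest on $\Ga_j$, gives $\Ga_j\subset\Ga(g_j)$. This contradicts $m\geq2$.

So $m=1$ and the convergence is smooth, and Theorem \ref{T:IFT} gives $\Ga_j=\Ga(g_j)$ for large $j$. Taking $g_j=g$, we see that every sequence of connected $g$-minimal hypersurfaces with bounded area and index has a constant subsequence. This is the finiteness statement. \qed

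\end{document}
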